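\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\A}{{\bf A}}
\newcommand{\X}{{\bf X}}
\newcommand{\Nm}{{\rm N}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}

\begin{document}

\title{Isometries of lattices and mean values}
\author{Claude}
\date{Autonomous unpublished manuscript}

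\begin{abstract}
We bound the average number of vectors in a small region for the lattices of a
genus that are preserved by a given isometry, assuming that the isometry
generates a primitive number field. The bound has the expected order of
magnitude down to scales that are a negative power of the discriminant. It holds
in every even rank $\geqslant 6$, for arbitrary orders, and without congruence
conditions. We deduce a sharp estimate for excursions into the cusps, and a
logarithmic bound for the closed geodesics of a single length in arithmetic
hyperbolic manifolds. Under a splitting condition at one place, we also obtain
equidistribution theorems and a Hasse principle for individual definite
lattices.
\end{abstract}

\maketitle

\section*{Introduction}

Gross and McMullen \cite{GM} asked which polynomials are characteristic
polynomials of isometries of even, unimodular lattices. Bayer-Fluckiger and
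Taelman \cite{BT} settled the irreducible case. Bayer-Fluckiger \cite{B} then
treated reducible polynomials, for which the Hasse principle can fail, and
decided when a given semi-simple $t\in{\rm SO}_{r,s}(\R)$ preserves such a
lattice; see also \cite{T}. These theorems are proved by gluing local solutions.
They therefore control the genus of the lattice, but nothing finer.

\medskip\noindent
{\bf Question.} {\it Which lattices of the genus carry the given symmetry, and
how are they distributed?}

\medskip
In the indefinite case, the lattices preserved by $t$ form compact torus orbits
in the space of all lattices; in signature $(1,n-1)$, these give the closed
geodesics of a given length. In the definite case isometries have finite order,
but $\Z[t]$ may be replaced by any order with involution. The question is then
whether a Hasse principle holds for one given lattice.

Let $E$ be a number field of degree $n=2m\geqslant 6$ with a non-trivial
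involution, let $F$ be the fixed field, and let $D_E$ be the absolute value of
the discriminant of $E$. We call $E$ {\it primitive} if the only subfields of
$F$ are $\Q$ and $F$, and $E$ has no quadratic subfield. This is the generic
case: it holds if the Galois group is the Weyl group of type $B_m$ or $D_m$.

\medskip\noindent
{\bf Example.} Fix an odd prime $p$. Let $E$ be a primitive CM field of degree
$24$ in which $p$ splits completely, with $E/F$ unramified at the finite primes.
If $D_E$ is large enough, then the Leech lattice is an ideal lattice over $E$,
and so is each of the other $23$ Niemeier lattices (Corollary \ref{ideal}).

\medskip
Our main result is a mean value theorem, Theorem \ref{mean}. On average over the
lattices preserved by $t$, the number of vectors of given norm in a small region
is at most a constant times the volume of the region, up to an error that is a
negative power of the discriminant. We prove it for every genus. Here is a
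special case.

Fix a maximal torus $H$ of ${\rm SO}_{r,s}$, where $r+s=n$, and a Euclidean norm
on $\R^{r,s}$. Let $t\in H(\R)$ have irreducible characteristic polynomial
$f\in\Z[X]$, and suppose that $E=\Q[X]/(f)$ is primitive. Let $\mathcal X(t)$ be
the set of even, unimodular lattices preserved by $t$, and suppose that it is
not empty. It is a finite union of compact $H(\R)$-orbits, and so carries a
natural probability measure.

\medskip\noindent
{\bf Theorem A.} {\it There is $\delta=\delta(n)>0$ such that, for all $R>0$,
the lattices of $\mathcal X(t)$ having a non-zero vector of length $<R$ form a
set of measure $O(R^{n-2}+D_E^{-\delta})$, uniformly in $t$.}

\medskip
The term $R^{n-2}$ is the order of magnitude of the Haar measure of this
condition. In particular, no mass escapes to infinity (Corollary \ref{cusp}).

Next, let $Y$ be a congruence quotient of the hyperbolic space of dimension
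$n-1$ attached to a lattice of signature $(1,n-1)$, and fix a base point. Let
$\alpha$ be a Salem number of degree $n$ with $\Q(\alpha)$ primitive; this is
automatic if $m$ is prime. We have (see Theorem \ref{log}):

\medskip\noindent
{\bf Theorem B.} {\it Among the closed geodesics of $Y$ of length $\log\alpha$,
the proportion that leave the ball of radius $u$ around the base point is}
$$O\bigl(\log\alpha\cdot(e^{-(n-2)u}+D_{\Q(\alpha)}^{-\delta})\bigr).$$

\medskip
So if the discriminant exceeds a fixed power of $\log\alpha$, most geodesics of
this one length stay within distance $\frac{\log\log\alpha}{n-2}+O(1)$ of the
base point. This is the rate that Sullivan's logarithm law \cite{Su} gives for a
random geodesic.

Theorems A and B need no congruence condition. With a splitting condition of
Linnik's type at one place, measure rigidity applies. The next two results are
Corollary \ref{unimod} and Theorem \ref{hasse}.

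\medskip\noindent
{\bf Theorem C.} {\it Let $r$ and $s$ be odd. Let $t_i$ be as above, with
pairwise non-isomorphic fields. Suppose that all roots of all the $f_i$ are
real, or that every $f_i$ has $n$ distinct roots in ${\bf F}_p$ for a fixed odd
prime $p$. Then the sets $\mathcal X(t_i)$ become equidistributed in the space
of even, unimodular lattices of $\R^{r,s}$.}

\medskip\noindent
{\bf Theorem D.} {\it Let $L$ be a positive definite lattice of rank $n$ whose
genus is a single spinor genus, and let $p\nmid 2\det L$ be a prime. Let $E$ be
primitive with $D_E$ large enough, and let $\mathcal R$ be an order of $E$,
stable under the involution, with $\mathcal R\otimes\Z_p\simeq\Z_p^n$. If
$\mathcal R$ acts on $L$ everywhere locally, then it acts on $L$.}

\medskip
Theorem C includes the K3 lattice. The corresponding statement for the closed
geodesics of a single length is Corollary \ref{geod}.

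For ternary forms, these questions go back to Linnik \cite{Li} and Duke
\cite{D}. In higher rank, the work on packets has concerned forms of
${\rm PGL}_n$. Einsiedler, Lindenstrauss, Michel and Venkatesh treated cubic
fields \cite{ELMV1,ELMV2}, and Khayutin \cite{K} proved entropy bounds in every
degree. The recent preprints \cite{OAI} treat totally real fields of prime
degree, and primitive quartic and sextic fields; through the isogeny $D_3=A_3$,
the quartic case is close to Theorem C in signature $(3,3)$. For averages over
all periodic tori up to a given size, see \cite{DL}.

We take from \cite{ELMV2} the plan of bounding an average number of vectors, and
of deducing from it tightness and positive entropy. There the bound comes from
subconvexity. Here the average is a Fourier coefficient of the diagonal
restriction of Hecke's Eisenstein series of weight one, that is, a sum of
divisor functions over the elements of $F$ of given trace. We estimate it by
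Shiu's sieve argument \cite{Sh} on the trace hyperplane, and use Stark's theorem
\cite{St} to compare the result with $L(1,\chi)$. A sieve is combined with such
a comparison in \cite{HKS} as well. Non-maximal orders are handled by the Gauss
sum estimates of \S\ref{sub} and \S\ref{main}.

Three limitations should be noted. We do not treat reducible polynomials or
imprimitive fields. If the quadratic space admits a hermitian structure, the
number of vectors does not distinguish the orthogonal group from a unitary
subgroup, and we do not prove equidistribution; Theorem D gets around this by an
isolation argument in the manner of \cite{CS,LW}. Finally, the threshold in
Theorem D is not effective.

\tableofcontents

\section{Orders and hermitian forms}\label{orders}

A {\it lattice} is a free $\Z$-module of finite rank with a $\Z$-valued
quadratic form $q$ whose polar form $b(x,y)=q(x+y)-q(x)-q(y)$ is non-degenerate.
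Any integral bilinear lattice is of this kind after scaling by $2$. Duals are
taken with respect to $b$. We fix a lattice $L_0$ of rank $n=2m\geqslant6$, and
set
$$V=L_0\otimes\Q,\qquad G={\rm SO}(V),\qquad \Delta=[L_0^\sharp:L_0].$$
The letter $\ell$ denotes a prime number. A subscript $\ell$ or $\fp$ denotes a
completion, and a hat denotes the product of all finite completions.

Let $E\subset{\rm End}(V)$ be a primitive field of degree $n$ with
$b(ex,y)=b(x,\overline ey)$. Let $\fd$ be the different of $F$, let $\chi$ be
the quadratic character of $E/F$, and write $\Tr={\Tr}_{F/\Q}$. For $\beta\in F$
we denote by $\beta_1,\dots,\beta_m$ the conjugates of $\beta$, and by $|\beta|$
the largest of their absolute values. Define $B:V\times V\to F$ by
$\Tr(\xi B(x,y))=b(\xi x,y)$ for all $\xi\in F$, and put $h(x)=B(x,x)/2$. Then
$$q=\Tr\circ h,\qquad h(ex)=e\overline e\,h(x),\qquad
B(ex,y)=B(x,\overline ey),$$
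and $h(x)\ne0$ for $x\neq0$.

Let $L\subset V$ be a lattice in the genus of $L_0$. Set
$$\mathcal O=\{\xi\in F\mid \xi L\subset L\},\quad D=|{\rm disc}\,\mathcal O|,
\quad \tilde L=O_EL,\quad M=\Delta\tilde L^\sharp .$$
The $O_E$-modules $M$ and $\tilde L$ satisfy $M\subset L\subset\tilde L$ and
$B(\tilde L,M)=\Delta\fd^{-1}$.

Implied constants may depend on $L_0$ and on the tori fixed in \S\ref{packets},
but never on $E$ or $L$. The letter $C$ denotes an exponent depending only on
$m$, whose value may change from line to line, and $\epsilon>0$ is arbitrary. In
all estimates we may assume that $D$ is large.

\begin{lemma}\label{disc}
The integers $D_E$ and $k_0=[\tilde L:M]$ are $O(D^C)$.
\end{lemma}

\begin{proof}
Let $I=[O_F:\mathcal O]$, so that $D=I^2D_F$, and let $L_1=IO_FL$. Then
$IL\subset L_1\subset L$, so $[L_1^\sharp:L_1]\leqslant\Delta I^{2n}$. Let $\fp$
be a prime of $F$, let $x,y$ be a basis of $L_{1,\fp}$, and let $\gamma$
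generate $\fd_\fp$. The map
$$e:z\mapsto\gamma(B(x,z)y-B(y,z)x)$$
preserves $L_{1,\fp}$. It is $F_\fp$-linear and skew-adjoint, and such maps form
a line, so $e\in E_\fp$. Moreover, $-e^2$ is the Gram determinant of $\gamma B$
on $L_{1,\fp}$. Taking relative discriminants, we see that the order
$\mathcal R$ of $E$ stabilizing $L_1$ satisfies
$$[O_E:\mathcal R]^2\,D_E/D_F^2\leqslant4^m\Delta I^{2n}.$$
For $k=I[O_E:\mathcal R]$ we have $k\tilde L\subset L$. Hence
$k\tilde L\subset\tilde L^\sharp$, and $\Delta k\tilde L\subset M$.
\end{proof}

Note that $h(\tilde L)\subset(2k_0)^{-1}\fd^{-1}$. The values of $h$ on
$\tilde L$ therefore have denominators $O(D^C)$.

\section{Packets}\label{packets}

Let $\X=G(\Q)\backslash G(\A)$. To $g\in G(\A)$ we attach the lattice
$L_g=V\cap g_f\hat L_0$, where $g_f$ is the finite part of $g$.

Fix a maximal torus $H_\infty$ of $G_\R$. It splits $V_\R$ into orthogonal
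summands $({\bf C},\pm z\overline z)$, $(\R^2,zz')$ and
$({\bf C}^2,{\Tr}_{{\bf C}/\R}\,zz')$. Let $|x|$ be the largest absolute value
of the coordinates $z,z'$ of $x$. The numbers $\pm z\overline z$ and $zz'$
define a map $h_\infty$ from $V_\R$ to a product $F_\infty$ of copies of $\R$
and ${\bf C}$.

Sometimes we also fix a prime $p\nmid2\Delta$ such that $L_{0,p}$ has
coordinates with $q=\sum x_jx_j'$. We then let $H_p$ be the diagonal torus, and
set $h_p(x)=(x_jx'_j)_j\in\Q_p^m$.

\begin{defn}
Let $E$ be as in \S\ref{orders}, and let $T\subset G$ be the torus
$e\overline e=1$. Let $g\in G(\A)$ satisfy $g_\infty^{-1}Tg_\infty=H_\infty$.
The associated {\it packet} is the image in $\X$ of the Haar probability measure
of $T(\Q)\backslash T(\A)$ under $\tau\mapsto\tau g$. Its {\it discriminant} is
the number $D$ attached to $L=L_g$. The packet is {\it split at $p$} if
$g_p^{-1}Tg_p=H_p$, and {\it split at $\infty$} if $H_\infty$ is split.
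\end{defn}

Let $\mathcal X$ be the space of lattices in $V_\R$ that belong to the genus of
$L_0$. Each group ${\rm O}(L_{0,\ell})$ contains a reflection, so the map
$g\mapsto g_\infty^{-1}L_g$ from $\X$ to $\mathcal X$ is onto. Let
$t\in H_\infty(\R)$ have irreducible characteristic polynomial $f$, with
$\Q[X]/(f)$ primitive. The set $\mathcal X(t)$ of lattices preserved by $t$ is a
finite union of compact $H_\infty(\R)$-orbits, by the finiteness theorem of
Borel and Harish-Chandra. We give each orbit the measure induced by one Haar
measure of $H_\infty(\R)$, and normalize the sum.

\begin{lemma}\label{Xt}
If $\mathcal X(t)\neq\varnothing$, its measure is a convex combination of images
of packets with field $\Q[X]/(f)$. If $f$ has $n$ distinct roots in
${\bf F}_p$, these packets can be chosen split at $p$.
\end{lemma}

\begin{proof}
If $t$ preserves $g_\infty^{-1}L_g$, then $g_\infty tg_\infty^{-1}$ generates a
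field $E\subset{\rm End}(V)$. Replacing $g$ by $\tau g$ defines an action of
$T(\Q)\backslash T(\A)$ on $\mathcal X(t)$ that extends the action of
$H_\infty(\R)$. This group is commutative, so the measure of $\mathcal X(t)$ is
invariant under it. This proves the first claim. Under the second hypothesis,
$L_{g,p}$ has a hyperbolic basis of eigenvectors. It then suffices to multiply
$g_p$ by an element of ${\rm SO}(L_{0,p})$.
\end{proof}

\subsection*{Unfolding}
From here to the end of \S\ref{main} we fix a packet and write $L=L_g$. We
transport the coordinates by $g_\infty$, and by $g_p$ if the packet is split at
$p$. Then $F\otimes\R=F_\infty$, and $h$ induces $h_\infty$ and $h_p$. For a
non-negative function $\Phi=\prod\Phi_v$ on $V\otimes\A$, set
$$\langle\Phi\rangle=\int_{T(\Q)\backslash T(\A)}\ \sum_{x\in V,\ x\ne0}
\Phi(\tau^{-1}x)\,d\tau .$$
Normalize the Haar measures so that $L_\ell$ and $\fd_\ell^{-1}$ have volume
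$1$, and so that $L\subset V_\R$ and $\fd^{-1}\subset F_\infty$ have covolume
$1$. Let $\rho_v$ be the density of the image of $\Phi_v\,dx$ under $h$. Let
$\lambda_\ell=\prod_{\fp|\ell}(1-\chi(\fp)/\Nm\fp)^{-1}$.

\begin{lemma}\label{unfold}
We have
$$\langle\Phi\rangle\leqslant\frac1{2L(1,\chi)}\sum_{\beta\in F^\times}
\rho_\infty(\beta)\prod_\ell\lambda_\ell\rho_\ell(\beta).$$
\end{lemma}

\begin{proof}
The non-zero vectors with $h(x)=\beta$ form at most one orbit of $T(\Q)$, and
this orbit is free. The quotient $dx/d\beta$ is an invariant volume form
$\omega$ on $T$, defined over $\Q$. By homogeneity under $E^\times$, it is the
same on all fibres. Hence
$\int_{T(\Q_v)}\Phi_v(\tau^{-1}x)|\omega|_v=\rho_v(h(x))$, up to normalizing
factors whose product is $1$. The Tamagawa number of $T$ is $2$ (see \cite{O}).
This means that $T(\Q)\backslash T(\A)$ has volume $2L(1,\chi)$ for the measure
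$|\omega|_\infty\prod\lambda_\ell|\omega|_\ell$.
\end{proof}

For $R>0$, put $\kappa_R(\beta)=\prod_j(1+\log(R^2/|\beta_j|))$ if
$|\beta|\leqslant R^2$, and $\kappa_R(\beta)=0$ otherwise. If $\Phi_\infty$ is
the indicator function of $|x|<R$, a computation on each summand of $V_\R$ gives
\begin{equation}\label{arch}
\rho_\infty\ll D_F^{-1/2}\kappa_R .
\end{equation}
Suppose that $R$ and the denominator of $\beta\in F^\times$ are $O(D^C)$. The
lower bound $|\Nm\beta|\gg D^{-C}$ then gives
\begin{equation}\label{trunc}
\kappa_R(\beta)\ll(\log D)^m .
\end{equation}

\section{Local densities and Gauss sums}\label{local}

Let $\fp$ be a prime of $F$, let $\mathfrak M\subset V_\fp$ be an
$O_{E,\fp}$-lattice, and let $x\in V_\fp$. Let $\fn$ be the ideal generated by
$h(\mathfrak M)$, and let $\fa=B(x,\mathfrak M)+\fn$. Then $h$ maps
$x+\mathfrak M$ into $h(x)+\fa$. Give both cosets their uniform probability
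measures, and let $\varrho$ be the density of the image of the first with
respect to the second.

\begin{lemma}\label{dens}
{\rm(a)} If $\fa\ne\fn$, then $\varrho=1$. The same holds if $\fp$ is odd and
$B(y,\mathfrak M)=\fa$ for all $y\in x+\mathfrak M$.

{\rm(b)} If $\fa=\fn$ and $\fp$ is unramified in $E$, then $x\in\mathfrak M$,
and
$$\varrho(\beta)=\Bigl(1-\frac{\chi(\fp)}{\Nm\fp}\Bigr)
\sum_{i=0}^a\chi(\fp)^i\quad\text{ when }(\beta)=\fp^a\fn .$$

{\rm(c)} If $\fa=\fn$ and $\fp$ is ramified in $E$, then $\varrho\leqslant2$.
\end{lemma}

\begin{proof}
(a) Divide $h(x+z)-h(x)$ by a generator of $\fa$. This gives an integral
quadratic polynomial in $z\in\mathfrak M$. In the first case its reduction is a
non-zero linear form. In the second case the reduction has no critical point, so
its linear part does not vanish on the radical of its quadratic part. In both
cases the reduction is $z_1+P(z_2)$ in a suitable basis. By Hensel's lemma, for
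fixed $z_2$ the polynomial is a measure preserving bijection of $O_{F,\fp}$.

(b) The lattice $\mathfrak M$ is $\fn$-modular, so $x\in\mathfrak M$. The
formula is the distribution of the norm on $O_{E,\fp}$.

(c) The image of Haar measure under the norm of a ramified quadratic extension
is twice the Haar measure restricted to the group of norms.
\end{proof}

Let $\psi$ be the standard character of $\Q_\ell$, with kernel $\Z_\ell$. For a
lattice $\Lambda\subset L_\ell$ and $\xi\in F_\ell$, set
$\Lambda_\xi=\{z\in\Lambda\mid\xi z\in\Lambda^\sharp\}$.

\begin{lemma}\label{gauss}
Let $x\in L_\ell$, and let
$\mathcal G=\int_{x+\Lambda}\psi(\Tr\xi h(y))\,dy$. Then
$$|\mathcal G|\leqslant\vol(\Lambda)\,[\Lambda:\Lambda_\xi]^{-1/2}
\qquad\text{and}\qquad|\mathcal G|\leqslant c_\ell/\Nm\fb .$$
Here $\fb$ is the denominator ideal of $\xi$, and
$c_\ell=|\Delta|_\ell^{-1/2}|m!|_\ell^{-1}$.
\end{lemma}

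\begin{proof}
Write $|\mathcal G|^2$ as a double integral, and put $y=y'+z$. The integral over
$y'$ vanishes unless $z\in\Lambda_\xi$. This gives the first bound. For
invertible $\xi$ we have $\Lambda_\xi\subset\xi^{-1}\Lambda^\sharp$, and
$\vol(\Lambda)\vol(\Lambda^\sharp)=|\Delta|_\ell^{-1}$. Hence
$|\mathcal G|\leqslant|\Delta|_\ell^{-1/2}|\Nm_{F/\Q}\xi|_\ell^{-1}$.

Since $q$ is integral on $L_\ell$, we may replace $\xi$ by $\xi+a$ with
$a\in\Z$. The largest absolute value of a coefficient of $\Nm_{F/\Q}(\xi+X)$ is
$\Nm\fb$. By interpolation,
$|\Nm_{F/\Q}(\xi+a)|_\ell\geqslant|m!|_\ell\,\Nm\fb$ for some
$a\in\{0,\dots,m\}$.
\end{proof}

Fix $N\in\Z$. For a compact open subset $W\subset L_\ell$, set
$$\sigma_\ell(W)=\lim_{a\to\infty}\ell^a\vol\{x\in W\mid q(x)\equiv N\bmod\ell^a\}
=\sum_{\xi\in\Q_\ell/\Z_\ell}\int_W\psi(\xi(q(x)-N))\,dx .$$
If $\Lambda\subset L_\ell$ is a lattice, the proof above bounds the integral
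over a coset of $\Lambda$ by $|\Delta|_\ell^{-1/2}|\xi|_\ell^{-m}$. As
$m\geqslant3$, the sum converges, and
\begin{equation}\label{sigma}
\sigma_\ell(\Lambda)\leqslant\vol(\Lambda)+2|\Delta|_\ell^{-1/2}\ell^{-2}.
\end{equation}

\section{The value of the $L$-function}\label{Lvalue}

The following consequence of Stark's work is well known; we include the proof.

\begin{lemma}\label{stark}
Fix $0<\eta<1$. Then $\prod_{\ell\leqslant D^\eta}\lambda_\ell\ll_\eta L(1,\chi)$.
In particular, $L(1,\chi)\gg(\log D)^{-m}$.
\end{lemma}

\begin{proof}
By \cite[Lemmas 3 and 8]{St}, there is $c=c(n)>0$ such that any zero of
$\zeta_E$ within $c/\log D_E$ of $1$ is a real zero of the zeta function of a
quadratic subfield. There is no such subfield. So all zeros $\rho$ of
$L(s,\chi)=\zeta_E(s)/\zeta_F(s)$ satisfy $|1-\rho|\gg1/\log D$.

Let $s_1=1+1/\log D$ and $1\leqslant s\leqslant s_1$. Then
$|s_1-\rho|\ll|s-\rho|$. By the Hadamard factorization, with sums over the
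non-trivial zeros,
$$\frac{L'}{L}(s,\chi)=\sum_\rho\frac{s-{\rm Re}\,\rho}{|s-\rho|^2}+O(\log D)
\ll\sum_\rho\frac{s_1-{\rm Re}\,\rho}{|s_1-\rho|^2}+\log D .$$
The same formula at $s_1$, where the Dirichlet series converges, shows that the
last sum is $O(\log D)$. Therefore $L(s_1,\chi)\ll L(1,\chi)$. Finally, Mertens'
estimates give
$L(s_1,\chi)\asymp_\eta\prod_{\ell\leqslant D^\eta}\lambda_\ell$.
\end{proof}

\section{Sublattices}\label{sub}

Our first estimate loses a factor $D^\epsilon$. In return, it applies to any
sublattice of $L$ and saves a power of its index.

\begin{prop}\label{convex}
Fix $R\geqslant1$. Let $L'\subset L$ have index $j\leqslant D^C$, and let $\Phi$
be the indicator function of $\{|x|<R\}\times\hat L'$. Then
$$\langle\Phi\rangle\ll_{R,\epsilon}D^\epsilon j^{-1/n}.$$
\end{prop}

\begin{proof}
Let $R_1=Rj^{1/n}$. On each line, a lattice has at least
$\lfloor j^{1/n}\rfloor$ times as many non-zero vectors with $|x|<R_1$ as with
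$|x|<R$. So we may replace $R$ by $R_1$, and must then prove the bound
$D^\epsilon$.

Let $M'=2jM\subset L'$, and let $\fn$ be the ideal generated by $h(M')$. The
ideal $\fn\fd$ is integral, of norm $O(D^C)$. For $x\in\hat L'$, the ideal
$\fa=B(x,M')+\fn$ lies between $\fn$ and $\fd^{-1}$. It therefore takes
$O(D^\epsilon)$ values.

Apply Lemma \ref{dens} to each coset of $\hat M'$ in $\hat L'$, and let
$k=2k_0D_E\Nm(\fn\fd)$. At every prime $\fp$, the product of $\varrho(\beta)$
with the Euler factor of $L(1,\chi)$ is at most $v_\fp(k\beta\fd)+1$, with an
extra factor $4$ if $\fp\mid k$. For $0<|\beta|\leqslant R_1^2$, the divisor
bound gives
$$\prod_\ell\lambda_\ell\rho_\ell(\beta)\ll D^\epsilon\sum_{\fa}\Nm(\fa\fd)\,
\vol\{x\in\hat L'\mid h(x)\in\beta+\hat\fa\}.$$

Fix a Schwartz function $\varphi\geqslant0$ on $F_\infty$, at least $1$ on
$|\beta|\leqslant1$, with compactly supported Fourier transform. By Lemmas
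\ref{unfold} and \ref{stark}, and by (\ref{arch}) and (\ref{trunc}),
$$\langle\Phi\rangle\ll D^\epsilon\sum_\fa\frac{\Nm(\fa\fd)}{\sqrt{D_F}}
\int_{\hat L'}\ \sum_{\beta\in F\cap(h(x)+\hat\fa)}\varphi(\beta/R_1^2)\,dx .$$
The inner sum runs over a coset of $\fa$, whose dual is
$(\fa\fd)^{-1}\subset(\fn\fd)^{-1}$. Poisson summation yields
$$\langle\Phi\rangle\ll D^\epsilon R_1^n
\sum_{\xi\in(\fn\fd)^{-1},\ |\xi|\ll R_1^{-2}}
\Bigl|\int_{\hat L'}\psi(\Tr\xi h(x))\,dx\Bigr| .$$

The term $\xi=0$ of this sum is $1/j=R^nR_1^{-n}$. Group the other terms by the
denominator $\fb$ of $\xi$, which divides $\fn\fd$. Each is $O(1/\Nm\fb)$ by
Lemma \ref{gauss}. Distinct elements of $\fb^{-1}$ are at distance at least
$\Nm\fb^{-1/m}$, so $\fb^{-1}$ has $O(R_1^{-n}\Nm\fb)$ non-zero elements in our
range. Each $\fb$ thus contributes $O(R_1^{-n})$ to the sum, and there are
$O(D^\epsilon)$ of them.
\end{proof}

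\section{A sieve on the trace hyperplane}\label{sievesec}

Let $S$ be a finite set of primes containing those that divide $D_E$. Let $O^S$
be the ring of elements of $F$ that are integral outside $S$. For non-zero
$\beta\in O^S$, let $\fu(\beta)$ be the part of $(\beta)$ prime to $S$. Set
$r(\fu)=\sum_{\fv|\fu}\chi(\fv)\geqslant0$ and $r(\beta)=r(\fu(\beta))$.

Fix $N\in\Z$. For $k$ prime to $S$, let $\pi$ be the uniform probability measure
on $\{\gamma\in O_F/kO_F\mid\Tr\gamma=N\}$. These measures are compatible as $k$
varies, and distinct primes are independent.

\begin{prop}\label{sieve}
Let $A\geqslant1$ and $z\geqslant2$. Suppose that $S$ contains all primes up to
a suitable bound $\ell_0(m,A)$. Let $w$ be a finite positive measure on $O^S$
such that
$$|w(\mathcal C)-Y\pi(\mathcal C)|\leqslant Z$$
for every $k\leqslant z^{10}$ prime to $S$ and every set $\mathcal C$ of classes
modulo $k$, where $Y,Z\geqslant0$. Then
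$$\sum_{\beta\ne0,\ \Nm\fu(\beta)\leqslant z^A}w(\beta)r(\beta)\ \ll_{m,A}\
Y\prod_{\ell\leqslant z,\ \ell\notin S}\lambda_\ell\ +\ Zz^{10}.$$
\end{prop}

\begin{proof}
We follow \cite{Sh}. All primes below lie outside $S$. Write $\fu=\fu(\beta)$,
let $\fu_\ell$ be its part above $\ell$, and let
$\fu_{\leqslant y}=\prod_{\ell\leqslant y}\fu_\ell$.

Let $\fv$ be an ideal above $\ell$, and let $c$ be the largest integer dividing
it. Then $\Tr\fv_\ell=c\Z_\ell$ and $c^m\leqslant\Nm\fv$. So
$\pi(\fv\mid\fu)\leqslant c/\Nm\fv\leqslant\Nm\fv^{-2/3}$, and
$\pi(\fv\mid\fu)=1/\Nm\fv$ if $c=1$. Hence
\begin{equation}\label{prob}
\pi(\fu_\ell\ne1)\leqslant m/\ell,\qquad
\pi(\Nm\fu_\ell=\ell^a)\leqslant(a+1)^m\ell^{-2a/3},
\end{equation}
and $\pi(\fu_\ell=\fp)=1/\ell+O(\ell^{-4/3})$ if $\Nm\fp=\ell$.

Put $K=A+1$ and $\ell_0=2m+e^{10K}$. Let $\mathcal E_\ell(\theta)$ be the mean
of $r(\fu_\ell)\Nm\fu_\ell^\theta$ with respect to $\pi$. For
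$0\leqslant\theta\leqslant K/\log\ell$ we have $\theta\leqslant1/10$, and
\begin{equation}\label{euler}
\mathcal E_\ell(\theta)=\lambda_\ell
\bigl(1+O(\theta\ell^{-1}\log\ell+\ell^{-17/15})\bigr).
\end{equation}

First discard those $\beta$ with $\Nm\fu_\ell>z^3$ for some $\ell\leqslant z$.
For each $\ell$ this is a condition to a modulus at most $z^4$, and its
probability is $O(z^{-2}(\log z)^m)$ by (\ref{prob}). As $r(\beta)\ll z^{1/4}$,
these $\beta$ contribute $O(Yz^{-1/2}+Zz^2)$. This is admissible.

To each remaining $\beta$ we attach an integer $i\geqslant0$ and an ideal $\fv$.
If $\Nm\fu_{\leqslant z}\leqslant z$, let $i=0$ and $\fv=\fu_{\leqslant z}$.
Otherwise, let $y$ be the least prime with $\Nm\fu_{\leqslant y}>z$, let
$\fv=\fu_{\leqslant y}$, and define $i\geqslant1$ by
$z^{1/(i+1)}<y\leqslant z^{1/i}$. In this case $z<\Nm\fv\leqslant z^4$ and
$i\leqslant\log z/\log\ell_0$.

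Put $z_i=z^{1/(i+1)}$. In both cases $\fu_\ell=\fv_\ell$ whenever
$\ell\leqslant z_i$ or $\ell\mid\Nm\fv$. Hence $\fu/\fv$ has at most $A(i+1)$
prime factors, and $r(\fu)\leqslant2^{A(i+1)}r(\fv)$.

Fix $i$ and $\fv$. The conditions at the primes dividing $\Nm\fv$ are defined
modulo $\Nm\fv^2\leqslant z^8$. We sift out the other primes
$\ell\leqslant z_i$ by Selberg's upper bound sieve of level $z^2$
\cite[Theorem 4.1]{HR}. The total weight of the corresponding $\beta$ is
$$\ll Y\prod_{\ell\leqslant z_i\ {\rm or}\ \ell|\Nm\fv}\pi(\fu_\ell=\fv_\ell)
\ +\ Zz^3 .$$
We multiply this by $2^{A(i+1)}r(\fv)$ and sum. The error terms add up to
$O(Zz^{10})$, since $\sum_i2^{A(i+1)}\ll z$ and $\sum_\fv r(\fv)\ll z^5$.

In the main terms, insert the factor $(\Nm\fv/z)^\theta\geqslant1$, where
$\theta=Ki/\log z$, and bound the sum over $\fv$ by an Euler product. For
$i\geqslant1$, the primes $z_i<\ell\leqslant z^{1/i}$ contribute a bounded
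factor. By (\ref{euler}), the sum over $\fv$ is therefore
$$\ll2^{Ai}e^{-Ki}\,Y\prod_{\ell\leqslant z_i}\mathcal E_\ell(\theta)
\ll2^{Ai}e^{-Ki}(i+1)^m\,Y\prod_{\ell\leqslant z}\lambda_\ell .$$
The sum over $i$ converges.
\end{proof}

\section{The mean value theorem}\label{main}

Let $N\in\Z$ and $0<R\leqslant R_0$. Let $U$ be a convex subset of the
hyperplane $\{\beta\in F_\infty\mid\Tr\beta=N\}$, which we equip with a fixed
Lebesgue measure. For $g\in\X$, set
$$\Theta(g)=\#\{x\in L_g,\ x\ne0\ \mid\ q(x)=N,\ \ |g_\infty^{-1}x|<R,\ \
h_\infty(g_\infty^{-1}x)\in U\}.$$

\begin{theo}\label{mean}
There are $\delta=\delta(n)>0$ and $c=c(L_0,H_\infty)$ such that every packet
$\mu$ of discriminant $D$ satisfies
$$\int\Theta\,d\mu\ \leqslant\ c\int_U\kappa_R(\beta)\,d\beta\ +\
O_{R_0}(D^{-\delta}).$$
Suppose that $\mu$ is split at $p$, and let $U_p\subset\Z_p^m$ be compact and
open. If we add the condition $h_p(g_p^{-1}x)\in U_p$ to the definition of
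$\Theta$, then the first term may be multiplied by
$\sigma_p(L_p\cap h^{-1}U_p)$. The error term then depends on $U_p$.
\end{theo}

\begin{proof}
We prove the second statement; for the first, omit all mention of $p$. We may
assume that $R_0\geqslant1$. Let $\eta=\eta(m)>0$ be small, and let $z=D^\eta$.
The elements $\beta$ that occur in Lemma \ref{unfold} have size at most $R_0^2$
and denominator $O(D^C)$. So the numerator of $(\beta)$ has norm at most $z^A$,
for some $A=A(m,\eta)$.

Let $S$ consist of the primes up to $\ell_0(m,A)$ and the primes dividing
$2p\Delta k_0D_E$. Their product is $O(D^C)$, so $\#S\ll\log D$. Let $S_0$ be
the set of $\ell\in S$ with $\ell\leqslant\eta\log D$. It contains the primes
dividing $2p\Delta$, and
\begin{equation}\label{S0}
\prod_{\ell\in S_0}\ell\leqslant z^2,\qquad
\sum_{\ell\in S\setminus S_0}\frac1\ell\ll1 .
\end{equation}
For $\ell\notin S$ we have $L_\ell=M_\ell=\tilde L_\ell$. Lemma \ref{dens} (b)
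shows that $\prod_{\ell\notin S}\lambda_\ell\rho_\ell(\beta)$ is $r(\beta)$ if
$\beta\in O^S$, and is $0$ otherwise.

\medskip\noindent{\bf Divisible vectors.}
We sort the vectors $x\in\hat L$ by the ideal $\fe\subset O_E$, supported on
$S$, such that $O_{E,\ell}\,x_\ell=\fe\tilde L_\ell$ for all $\ell\in S$. Let
$\Phi_\fe$ be the corresponding part of the function that defines $\Theta$. At
the primes of $S$, the ideal $(h(x))$ is the product of $\Nm_{E/F}\fe$ and the
ideal generated by $h(\tilde L)$. So only ideals with $\Nm\fe\leqslant D^C$
contribute. There are $O(D^\epsilon)$ of them, because
$\sum_\fe\Nm\fe^{-\epsilon}\leqslant\prod_{\ell\in S}(1-\ell^{-\epsilon})^{-n}
\ll D^\epsilon$.

Let $j$ be the index of $L\cap\fe\tilde L$ in $L$. Then
$j\tilde L\subset\fe\tilde L$, so $j\in\fe$, and
$\Nm\fe^{1/n}\leqslant j\leqslant\Nm\fe$. By Proposition \ref{convex}, the
ideals with $\Nm\fe>z$ contribute $O(D^\epsilon z^{-1/n^2})$ in total.

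\medskip\noindent{\bf The densities at $S$.}
Now fix $\fe$ with $\Nm\fe\leqslant z$. Let $\Sigma$ be the union of $S_0$ and
the set of primes dividing $\Nm\fe$. Choose $a$ such that $U_p$ is a union of
classes modulo $p^a$, and set
$$Q_0=2p^a\,\Nm\fe\prod_{\ell\in\Sigma}\ell,\qquad Q=\Delta Q_0^2\ll z^8 .$$

For $\ell\in\Sigma$, let $W_\ell$ be the set of $x\in L_\ell$ that generate
$\fe\tilde L_\ell$, with the extra condition $h(x)\in U_p$ if $\ell=p$. It is a
union of cosets of $Q_0L_\ell$. Let $x\in W_\ell$ and $\mathfrak M=Q_0M_\ell$.
Then $\mathfrak M\subset2\ell O_{E,\ell}\,x$, so
$h(\mathfrak M)\subset\ell B(x,\mathfrak M)$. Moreover,
$B(x,\mathfrak M)\supset Q\fd_\ell^{-1}$. By Lemma \ref{dens} (a), the density
$\rho_\ell$ is invariant under translation by $Q\fd_\ell^{-1}$.

Let $\ell\in S\setminus\Sigma$. Then $\ell$ is odd and
$M_\ell=\tilde L_\ell^\sharp$, and we count vectors $x$ that generate
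$\tilde L_\ell$. Let $\fp\mid\ell$. There are two cases.
\begin{itemize}
\item Suppose that $M_\fp\ne\tilde L_\fp$. The ideal $M_\fp\tilde L_\fp^{-1}$ is
stable under the involution, so it lies in every prime above $\fp$. Hence every
$y\in x+M_\fp$ generates $\tilde L_\fp$, and $B(y,M_\fp)=\fd_\fp^{-1}$. Lemma
\ref{dens} (a) gives $\varrho=1$.
\item Suppose that $M_\fp=\tilde L_\fp$. This $O_E$-lattice is self-dual, so the
odd prime $\fp$ is unramified in $E$. Lemma \ref{dens} (b) gives
$\varrho\leqslant1+1/\ell$ at the values of generators.
\end{itemize}
Therefore
$$\rho_\ell(\beta)\leqslant(1+1/\ell)^m
\vol\{x\in L_\ell\mid h(x)\in\beta+\fd_\ell^{-1}\}.$$

Put $W=\prod_{\ell\in\Sigma}W_\ell\times\prod_{\ell\in S\setminus\Sigma}L_\ell$.
For $\beta\in O^S$, set
$$w_0(\beta)=Q^m\vol\{x\in W\mid h(x_\ell)\in\beta+Q\fd_\ell^{-1}
\text{ for all }\ell\in S\}.$$
Lemma \ref{unfold}, together with (\ref{arch}) and (\ref{S0}), now gives
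\begin{equation}\label{reduced}
\langle\Phi_\fe\rangle\ll
\frac{\prod_{\ell\in S}\lambda_\ell}{L(1,\chi)\sqrt{D_F}}
\sum_{\beta\in O^S\cap U,\ \beta\ne0}\kappa_R(\beta)\,w_0(\beta)\,r(\beta).
\end{equation}

\medskip\noindent{\bf Distribution in residue classes.}
Let $\mathcal K$ be a cube of side $1/z$ in the hyperplane $\Tr\beta=N$, with
centre $\beta_0$. For $\gamma\in F_\infty$, write
$\gamma^0=\gamma-\Tr(\gamma)/m$. Set
$$\varphi(\beta)=\varphi_0(\Tr\beta-N)\,\varphi_1(z(\beta-\beta_0)^0),\qquad
w=w_0\varphi .$$
Here $\varphi_0$ and $\varphi_1$ are fixed non-negative Schwartz functions with
compactly supported Fourier transforms. We require that $\varphi_0(0)=1$, that
$\varphi_0$ vanish at the other integers, and that $\varphi_1\geqslant1$ on the
unit cube centred at $0$.

Let $k\leqslant z^{10}$ be prime to $S$, and let $\gamma\in O_F$. For $x\in W$,
let $y(x)$ be the finite adele of $F$ that equals $h(x)$ at $S$ and $\gamma$
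elsewhere. By Poisson summation over cosets of $Qk\fd^{-1}$,
\begin{align*}
\sum_{\beta\equiv\gamma\bmod k}w(\beta)
&=Q^m\int_W\ \sum_{\beta\in F\cap(y(x)+Qk\hat\fd^{-1})}\varphi(\beta)\,dx\\
&=\frac{c_0\sqrt{D_F}}{k^m}\sum_{\xi\in(Qk)^{-1}O_F}\hat\varphi(\xi)
\int_W\psi(\Tr\xi y(x))\,dx .
\end{align*}
The Fourier transform is taken for a fixed Lebesgue measure on $F_\infty$, and
$c_0$ is a constant.

To sum the terms with $\xi\in\Q$, apply Poisson summation to $\varphi_0$. They
give $Y\pi(\gamma)$, where $Y=c_1\sqrt{D_F}\,z^{1-m}\sigma(\fe)$ for a constant
$c_1$, and
$$\sigma(\fe)=Q\vol\{x\in W\mid q(x)\equiv N\bmod Q\}
=\prod_{\ell\in\Sigma}\sigma_\ell(W_\ell).$$
The last equality follows from the translation invariance proved above, since
$\Tr(Q\fd^{-1})=Q\Z$.

The other terms have $|\xi|\ll z$, so there are $O(z^C)$ of them. Fix one. The
set $W$ is a union of cosets of $\Lambda=\prod_{\ell\in S}QL_\ell$. By Lemma
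\ref{gauss}, the integral over $W$ is at most $j^{-1/2}$ in absolute value,
where $j=[\Lambda:\Lambda_\xi]$. Now $j\Delta Q^2\xi$ preserves $L_\ell$ for
$\ell\in S$, and $k\xi$ preserves $L_\ell$ for $\ell\notin S$. Hence
$$\xi'=jk\Delta Q^2\xi\in\mathcal O .$$
This element is irrational, so it generates $F$. It follows that
$$D\leqslant|{\rm disc}\,\Z[\xi']|\leqslant(2|\xi'|)^{m^2},$$
and therefore $j\gg D^{1/m^2}z^{-C}$.

Summing over $\gamma$, we see that the hypothesis of Proposition \ref{sieve}
holds with $Z\ll\sqrt{D_F}\,z^CD^{-1/(2m^2)}$, where $C$ does not depend on
$\eta$. If $\mathcal K$ meets the support of $\kappa_R$, we get
\begin{equation}\label{cube}
\frac1{\sqrt{D_F}}\sum_{\beta\in O^S\cap\mathcal K,\ \beta\ne0}w_0(\beta)r(\beta)
\ll z^{1-m}\sigma(\fe)\prod_{\ell\leqslant z,\ \ell\notin S}\lambda_\ell
+z^CD^{-1/(2m^2)}.
\end{equation}
The constant in front of the first term does not depend on $R_0$ or $U_p$.

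\medskip\noindent{\bf Conclusion.}
The vectors of $L_\ell$ that do not generate $\tilde L_\ell$ lie in at most $n$
proper sublattices. By (\ref{sigma}) and (\ref{S0}),
\begin{align*}
\sum_\fe\sigma(\fe)&\leqslant\sigma_p(L_p\cap h^{-1}U_p)
\prod_{\ell\in S_0,\ \ell\ne p}\sigma_\ell(L_\ell)
\prod_{\ell\in S\setminus S_0}\Bigl(1+\frac{2n}\ell\Bigr)\\
&\ll\sigma_p(L_p\cap h^{-1}U_p).
\end{align*}
By (\ref{S0}) and Lemma \ref{stark}, the product of the $\lambda_\ell$ over all
$\ell$ with $\ell\in S$ or $\ell\leqslant z$ is $O(L(1,\chi))$.

Cover the convex set $U\cap\{|\beta|\leqslant R^2\}$ by a grid of cubes of side
$1/z$, and insert (\ref{cube}) into (\ref{reduced}). Consider the cubes within
$z^{-1/2}$ of the boundary of this set, or of a locus $\beta_j=0$. They have
total volume $O(z^{-1/2})$, and on them we use (\ref{trunc}). On each of the
other cubes, $\sup\kappa_R\leqslant2\inf\kappa_R$. This gives the stated main
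term, with a total error
$$O\bigl(D^\epsilon(z^{-1/n^2}+z^{-1/2}+z^CD^{-1/(2m^2)})\bigr).$$
It remains to choose $\eta$ with $C\eta<1/(4m^2)$.
\end{proof}

\section{Cusps and closed geodesics}\label{cusps}

\begin{coro}\label{cusp}
Let $\mu$ be a packet and let $R>0$. The set of $g\in\X$ such that
$g_\infty^{-1}L_g$ has a non-zero vector with $|x|<R$ has $\mu$-measure
$O(R^{n-2}+D^{-\delta})$. Every weak limit of packets with $D\to\infty$ is a
probability measure.
\end{coro}

\begin{proof}
We may assume that $R<1/m$. Such a vector has $|q(x)|<1$, so $q(x)=0$. Apply
Theorem \ref{mean} with $N=0$, taking for $U$ the whole hyperplane. By
homogeneity, $\int_U\kappa_R$ is a constant times $R^{2(m-1)}$. The second claim
follows from Mahler's criterion.
\end{proof}

By Lemmas \ref{disc} and \ref{Xt}, this proves Theorem A, with a smaller value
of $\delta$.

\medskip
Now let $L_0$ have signature $(1,n-1)$, and let $K$ be an open subgroup of
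${\rm SO}(\hat L_0)$. Put $\Gamma=G(\Q)\cap G(\R)^\circ K$, and let $Y$ be the
quotient of hyperbolic $(n-1)$-space by $\Gamma$. Its frame bundle
$\Gamma\backslash G(\R)^\circ$ is a connected component of $\X/K$. We have
$H_\infty(\R)^\circ=\R_{>0}\times{\rm SO}(2)^{m-1}$, and the first factor gives
the geodesic flow. By a closed geodesic of length $\log\alpha$ we mean a
conjugacy class in $\Gamma$ with this translation length; it need not be
primitive.

Let $\alpha$ be a Salem number of degree $n$ such that the only subfields of
$F=\Q(\alpha+\alpha^{-1})$ are $\Q$ and $F$. Then $E=\Q(\alpha)$ is primitive.
Indeed, a quadratic subfield would be real and would generate $E$ over $F$,
whereas $E$ is not totally real.

\begin{lemma}\label{classes}
The closed geodesics of length $\log\alpha$ fall into classes with the following
properties. The geodesics of a class have the same primitive length. Their
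normalized length measure is the projection of the normalized restriction of a
packet, with field $E$, to $\Gamma\backslash G(\R)^\circ$. The mass of this
restriction is bounded below in terms of $K$.
\end{lemma}

\begin{proof}
An element $\gamma\in\Gamma$ of translation length $\log\alpha$ generates a copy
of $E$ in ${\rm End}(V)$. Put two such elements in the same class if they are
conjugate both in $G(\Q)$ and in $G(\R)^\circ K$.

Choose $g_\infty\in G(\R)^\circ$ such that $t=g_\infty^{-1}\gamma g_\infty$ lies
in $H_\infty(\R)^\circ$ and translates forwards. Take the packet of
$g=(g_\infty,1)$. Suppose that $\tau g=\gamma_1g'$, with $\gamma_1\in G(\Q)$ and
$g'\in G(\R)^\circ K$. Then
$\gamma_1^{-1}\gamma\gamma_1=g'_\infty t(g'_\infty)^{-1}$ lies in the class of
$\gamma$, and every member of the class arises in this way. The centralizer of
$t$ in $G(\R)^\circ$ is $H_\infty(\R)^\circ$. So the geodesics of the class
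correspond to the $H_\infty(\R)^\circ$-orbits of the packet in
$\Gamma\backslash G(\R)^\circ$. Since $T(\A)$ is commutative, these orbits have
equal stabilizers and equal masses.

By strong approximation, the components of $\X/K$ are the fibres of a
homomorphism from $G(\A)$ to a finite abelian group. The mass of the restriction
is at least the inverse of the order of this group.
\end{proof}

\begin{theo}\label{log}
There is $\delta=\delta(n)>0$ such that the proportion of closed geodesics of
length $\log\alpha$ that leave the ball of radius $u$ around a fixed point of
$Y$ is $\ll_Y\log\alpha\cdot(e^{-(n-2)u}+D_E^{-\delta})$.
\end{theo}

\begin{proof}
It suffices to treat one class. By reduction theory, a point at distance more
than $u-1$ from the base point gives a lattice with a non-zero vector of length
$O(e^{-u})$. By Corollary \ref{cusp} and Lemma \ref{classes}, these points have
normalized length measure $O(e^{-(n-2)u}+D^{-\delta})$. A geodesic that reaches
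distance $u$ spends a proportion at least $\min(1,1/\log\alpha)$ of its length
at such points. The numbers $\log\alpha$ are bounded below in a fixed degree,
and Lemma \ref{disc} finishes the proof.
\end{proof}

\section{Limit measures}\label{limits}

Let $v$ be $\infty$ or $p$. In this section, $\mu$ is a weak limit of packets
that are split at $v$ and whose discriminants tend to infinity. It is a
probability measure, invariant under $A=H_v(\Q_v)$.

For a $\Q$-group ${\bf L}$, set ${\bf L}_*={\bf L}(\R)$ if $v=\infty$, and
${\bf L}_*={\bf L}(\R)\times{\bf L}(\Q_p)$ if $v=p$. Fix an open subgroup $K^v$
of $\prod_{\ell\ne v}{\rm SO}(L_{0,\ell})$. The space $X=\X/K^v$ is a finite
union of quotients $\Gamma\backslash G_*$ by arithmetic lattices. We also write
$\mu$ for the image of $\mu$ in $X$.

Call $x\in L_g$ {\it regular} if no coordinate of
$h_v(g_v^{-1}x)\in\Q_v^m$ is zero. Every $L_g$ has regular vectors, since it is
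Zariski dense. For $N\in\Z$ and $R>0$, define a measure $\vartheta_{N,R}$ on the
hyperplane $\sum\beta_j=N$ of $\Q_v^m$ as follows: $\vartheta_{N,R}(U)$ is the
$\mu$-average of the number of regular $x\in L_g$ with
$$q(x)=N,\qquad|g_\infty^{-1}x|<R,\qquad h_v(g_v^{-1}x)\in U.$$

\begin{lemma}\label{ac}
The measure $\vartheta_{N,R}$ is absolutely continuous. Its density is locally
bounded on the set where all $\beta_j\neq0$.
\end{lemma}

\begin{proof}
If $U$ is open, the counting function is lower semi-continuous. So Theorem
\ref{mean} passes to the limit, without its error term. For $v=\infty$, note
that $\kappa_R$ is locally bounded on the set in question. For $v=p$, the number
$\sigma_p(L_p\cap h^{-1}U_p)$ is the integral of
$\prod_j(1-1/p)(v_p(\beta_j)+1)$ over the part of the hyperplane in $U_p$.
\end{proof}

\begin{prop}\label{selfadj}
For $\mu$-almost all $g$, every self-adjoint $\xi\in{\rm End}(V)$ that commutes
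with $g_vAg_v^{-1}$ is a scalar.
\end{prop}

\begin{proof}
Such a $\xi$ acts on the $m$ hyperbolic planes by algebraic numbers
$\xi_1,\dots,\xi_m$. Let $x\in L_g$ be regular, and let $\beta=h_v(g_v^{-1}x)$.
Then $\sum\xi_j\beta_j=b(\xi x,x)/2$ is rational. If the $\xi_j$ are not all
equal, this puts $\beta$ in a fixed countable union of proper affine subspaces
of the hyperplane $\sum\beta_j=q(x)$. By Lemma \ref{ac}, this union is null for
every $\vartheta_{N,R}$.
\end{proof}

\begin{prop}\label{entropy}
Let $a\in A$ be such that no root has absolute value $1$ at $a$. Then $a$ has
positive entropy for almost every $A$-ergodic component of $\mu$.
\end{prop}

\begin{proof}
For a small neighbourhood $\mathcal B$ of $1$ in $G_*$, put
$\mathcal B_k=\bigcap_{|j|\leqslant k}a^j\mathcal Ba^{-j}$. The $v$-component of
an element of $\mathcal B_k$ is within $O(e^{-ck})$ of $A$, where $c>0$ depends
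only on $a$.

Let $g_0\in G(\A)$, and choose a regular $x\in L_{g_0}$. Let $g\in g_0G_*$ be
near $g_0$, and let $g'\in g\mathcal B_k$. Then $x\in L_{g'}$, and
$h_v((g'_v)^{-1}x)$ is within $O(e^{-ck})$ of $h_v(g_v^{-1}x)$. By Lemma
\ref{ac}, for every compact $\Omega\subset X$ and every sufficiently small
$\mathcal B$,
\begin{equation}\label{bowen}
\mu(y\mathcal B_k)\ll_\Omega e^{-ck}\qquad(y\in\Omega).
\end{equation}

The rest is the usual covering argument; cf.\ \cite[\S3]{ELMV1}. Suppose that
the components of entropy zero have positive total mass. Let $\mu'$ be the
normalized restriction of $\mu$ to them. It has entropy zero and satisfies
(\ref{bowen}). Given $\epsilon>0$, choose $\Omega$ with
$\mu'(\Omega)>1-\epsilon$. Take $\mathcal B$ much smaller than the injectivity
radius on $\Omega$; we may shrink $K^v$ to make the groups $\Gamma$ torsion
free. Let $\mathcal P$ be a finite partition made of $X\setminus\Omega$ and of
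sets much smaller than $\mathcal B$.

For large $k$, there is a subset of $\Omega$ of $\mu'$-measure at least $1/2$
with two properties. It meets only $e^{o(k)}$ atoms of
$\bigvee_{|j|\leqslant k}\mathcal Pa^j$. Its points $y$ satisfy
$ya^j\notin\Omega$ for only $O(\epsilon k)$ values $|j|\leqslant k$.

Follow one such atom from time $0$. At a time spent in $\Omega$, a small
displacement between two of its points stays small, by injectivity. At any other
time we restore this by cutting the atom into a number of pieces bounded in
terms of $a$. So the atom is covered by $e^{O(\epsilon k)}$ sets $y\mathcal B_k$
with $y\in\Omega$. Therefore $1\ll e^{o(k)+O(\epsilon k)-ck}$, which is false
for small $\epsilon$.
\end{proof}

We use the following special case of the classification theorem of Einsiedler
and Lindenstrauss \cite[Theorems 1.1 and 1.5]{EL}.

\begin{theo}\label{EL}
Let $\nu$ be an $A$-invariant and ergodic probability measure on
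$\Gamma\backslash G_*$. Then $\nu$ is carried by a closed orbit
$\Gamma{\bf L}_*g$, where ${\bf L}$ is a connected reductive $\Q$-subgroup of
$G$ with anisotropic centre, and $A\subset g_v^{-1}{\bf L}(\Q_v)g_v$.

Suppose that the derived group ${\bf L}'$ is absolutely almost simple of rank at
least $2$, and that some element of $A$ has positive entropy. Then $\nu$ is
invariant under a subgroup of finite index of $g_v^{-1}{\bf L}'(\Q_v)g_v$.
\end{theo}

A {\it hermitian structure} on $V$ is a skew-adjoint $J\in{\rm End}(V)$ such
that $J^2$ is a rational number that is not a square. Its centralizer in $G$ is
a unitary group ${\rm U}(J)$. We write $G(\Q_v)^+$ and $G(\A)^+$ for the images
of the corresponding groups of points of the spin group.

\begin{prop}\label{dichotomy}
For almost every ergodic component $\nu$ of $\mu$, one of the following holds.

{\rm(i)} The measure $\nu$ is invariant under $G(\Q_v)^+$.

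{\rm(ii)} We have ${\bf L}={\rm U}(J)$ for a hermitian structure $J$, and $\nu$
is invariant under $g_v^{-1}{\bf L}'(\Q_v)g_v\simeq{\rm SL}_m(\Q_v)$.
\end{prop}

\begin{proof}
If ${\bf L}=G$, then (i) follows from Proposition \ref{entropy} and Theorem
\ref{EL}. Otherwise ${\bf L}$ is a proper subgroup of maximal rank. Its root
system is a product of systems of types $A$ and $D$ on disjoint sets of indices,
so $V\otimes\overline\Q$ is reducible.

The commutant of ${\bf L}$ in ${\rm End}(V)$ is therefore larger than $\Q$. It
is stable under adjunction. It is commutative and \'etale, since it commutes
with a maximal torus. By Proposition \ref{selfadj}, its self-adjoint elements
are scalars. So it is $\Q[J]$, with $J$ skew-adjoint and $J^2\in\Q^\times$.

Hence $V\otimes\overline\Q$ is a sum of two irreducible isotropic subspaces, and
${\bf L}$ is the centralizer of $J$. Its centre is anisotropic, so $J^2$ is not
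a square. The group ${\bf L}$ is split at $v$, and ${\bf L}'$ has type $A_{m-1}$
with $m-1\geqslant2$. Now apply Theorem \ref{EL} again.
\end{proof}

\section{Equidistribution}\label{equi}

\begin{theo}\label{duke}
Suppose that $V$ has no hermitian structure. Then every weak limit of packets
that are split at $v$, and whose discriminants tend to infinity, is a
$G(\A)^+$-invariant probability measure.
\end{theo}

\begin{proof}
By Proposition \ref{dichotomy}, applied for every $K^v$, the limit is invariant
under $G(\Q_v)^+$. This subgroup is normal in $G(\A)$. So the lift of the limit
to $G(\A)$ is left invariant under the closure of $G(\Q)G(\Q_v)^+$. By strong
approximation, this closure contains the normal subgroup $G(\A)^+$.
\end{proof}

If $V$ has a hermitian structure with $J^2=d$, then $\det b=(-d)^m$ modulo
squares. Moreover, the signature $(r,s)$ has $r$ and $s$ even if $d<0$, and has
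$r=s$ if $d>0$.

\begin{coro}\label{unimod}
Theorem {\rm C} holds.
\end{coro}

\begin{proof}
We have $\det b=-1$, and $m$ is odd because $r\equiv s\bmod8$. So $V$ has no
hermitian structure. By Hermite's theorem and Lemma \ref{disc}, the
discriminants of all the packets in Lemma \ref{Xt} tend to infinity. By Theorem
\ref{duke}, every limit on $\mathcal X$ is a $G(\R)^\circ$-invariant probability
measure. There is only one such measure. Indeed, the genus has one class, and
${\rm O}(L_0)$ meets all four components of ${\rm O}_{r,s}(\R)$, so
$G(\R)^\circ$ is transitive on $\mathcal X$.
\end{proof}

\begin{coro}\label{geod}
Let $Y$ be as in {\rm\S\ref{cusps}}, and let $p\nmid2\Delta$ satisfy
${\rm SO}(L_{0,p})\subset K$. Let $\alpha_i$ be Salem numbers of degree $n$ that
generate distinct primitive fields, and such that $\log\alpha_i$ is the length
of a closed geodesic. Suppose that the minimal polynomial of each $\alpha_i$ has
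$n$ distinct roots in ${\bf F}_p$. Then the closed geodesics of length
$\log\alpha_i$ become equidistributed in the unit tangent bundle of $Y$.
\end{coro}

\begin{proof}
The signature excludes hermitian structures. As in Lemma \ref{Xt}, the packets
of Lemma \ref{classes} can be made split at $p$ without changing their images in
$\X/K$. By Theorem \ref{duke}, every limit restricts to a multiple of the Haar
measure on $\Gamma\backslash G(\R)^\circ$. By Lemma \ref{classes}, this multiple
is not zero.
\end{proof}

\section{Definite lattices}\label{definite}

In the last two sections $L_0$ is positive definite, and its genus is a single
spinor genus. This is the case for unimodular lattices \cite[\S102]{OM}.
Hermitian structures are now allowed.

\begin{theo}\label{dense}
A packet that is split at $p$ and has sufficiently large discriminant contains a
point $g$ with $L_g\simeq L_0$.
\end{theo}

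\begin{proof}
We work in the compact space $X/G(\R)$, on which $G(\Q_p)$ acts with discrete
stabilizers. The points with $L_g\simeq L_0$ form an open set. By strong
approximation and the hypothesis on the genus, this set meets every
$G(\Q_p)^+$-orbit. Take a convergent sequence of packets with $D\to\infty$, and
let $\mathcal Y$ be the closure of the union of their supports. It is
$A$-invariant, and it suffices to show that it contains a $G(\Q_p)^+$-orbit.

Take an ergodic component $\nu$ of the limit as in Proposition \ref{dichotomy},
with support inside that of the limit. In case (i) we are done, so assume (ii).
Let $\Pi=g_p^{-1}{\bf L}(\Q_p)g_p\simeq{\rm GL}_m(\Q_p)$, and let
$\Pi'\simeq{\rm SL}_m(\Q_p)$ be its derived group. Since $\Pi=\Pi'A$, the image
of $\nu$ is the invariant measure on a compact $\Pi$-orbit
$\mathcal Z\subset\mathcal Y$. No packet meets $\mathcal Z$. Otherwise a
rational conjugate of $J$ would commute with $T$, and would generate a quadratic
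subfield of $E$.

Number the weights $\pm e_j$ of $A$ so that $\Pi$ has the roots $e_j-e_k$. Let
$U^\pm$ be the abelian groups with roots $\pm(e_j+e_k)$. The centre of ${\bf L}$
is an anisotropic torus that is split at $p$, so it has $p$-units of infinite
order. This gives an element $c\in G(\Q_p)^+$, central in $\Pi$, that fixes
$\mathcal Z$ pointwise, and such that $u\mapsto c^{-1}uc$ expands $U^+$ and
contracts $U^-$.

Let $A_0\subset A$ be the group of elements whose weights are powers of $p$. By
the theorems of Poincar\'e and Howe--Moore, we can choose $z\in\mathcal Z$ with
two properties. It is recurrent under every element of $A_0$. Its orbit is dense
in the compact set $z\Pi'$ under every non-trivial element of $A_0\cap\Pi'$, and
under every root group of $\Pi'$.

\medskip\noindent{\bf One root group.}
There are points $z\pi_iu_i^+u_i^-$ of the packets, with $\pi_i\in\Pi$ and
$u_i^\pm\in U^\pm$ all tending to $1$. The elements $u_i^\pm$ are not both
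trivial. After passing to a subsequence and exchanging the signs if necessary,
we have $u_i^+\ne1$. Multiply by powers of $c$ that expand $u_i^+$ to size
about $1$, and pass to the limit. This gives $zu\in\mathcal Y$ for some
non-trivial $u\in U^+$.

We may assume that $u$ has a non-trivial component $u_0$ in the root group $U_0$
of $e_1+e_2$. Choose $a\in A_0$ with $e_1(a)=e_2(a)=1$ that contracts the other
components. By recurrence under $a$, we get $zu_0\in\mathcal Y$. The element of
$A_0\cap\Pi'$ with weights $(p,p^{-1},1,\dots,1)$ commutes with $u_0$, so
$z\Pi'u_0\subset\mathcal Y$. As $m\geqslant3$, the group $A\cap\Pi'$ acts
transitively on $U_0\setminus\{1\}$. Hence $z\Pi'U_0\subset\mathcal Y$.

\medskip\noindent{\bf The whole group.}
The root group $U_1\subset\Pi'$ of $e_1-e_2$ commutes with $U_0$. By Ratner's
orbit closure theorem \cite[Theorem 2]{R}, the closure of the unipotent orbit
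$zU_1U_0$ is an orbit $zP$ of a closed subgroup $P\supset U_1U_0$. We have
$z\Pi'\subset zP\subset\mathcal Y$. Thus $P\cap\Pi'$ is an open, unbounded
subgroup of ${\rm SL}_m(\Q_p)$, and so it equals $\Pi'$. The conjugates of $U_0$
under $\Pi'$ generate $U^+$. Therefore $zU^+\subset\mathcal Y$.

Let $K_0\subset G(\Q_p)^+$ be a principal congruence subgroup. Its Iwahori
factorization and the relation $zc=z$ give $zK_0c^k\subset zU^+K_0$ for
$k\geqslant0$. By Howe--Moore, $c$ is mixing on $zG(\Q_p)^+$. So $zU^+K_0$ is
dense in this orbit for every $K_0$, and $\mathcal Y$ contains $zG(\Q_p)^+$.
\end{proof}

\section{The Hasse principle}\label{hassesec}

Let $\mathcal R$ be an order of $E$ that is stable under the involution. We say
that $\mathcal R$ {\it acts on} $L_0$ if it embeds in ${\rm End}(L_0)$ in such a
way that $b(ex,y)=b(x,\overline ey)$. It acts {\it everywhere locally} if such
embeddings exist after tensoring with $\R$ and with each $\Z_\ell$.

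\begin{theo}\label{hasse}
Fix a prime $p\nmid2\Delta$. There is a constant $D_0=D_0(L_0,p)$ with the
following property. Let $E$ be primitive of degree $n$ with $D_E>D_0$, and
suppose that $\mathcal R\otimes\Z_p\simeq\Z_p^n$. If $\mathcal R$ acts on $L_0$
everywhere locally, then it acts on $L_0$.
\end{theo}

\begin{proof}
We first find an action on some lattice of the genus, by the argument of
\cite{BT,B}. Write $E=F(\sqrt d)$ and $q_\gamma(x)=\Tr(\gamma x\overline x)$.
The local actions identify $V\otimes\Q_v$ with $(E\otimes\Q_v,q_{\gamma_v})$,
where $\gamma_v$ is a norm for almost all $v$. By \cite[Theorem 4.3]{BCM}, the
Hasse--Witt invariants satisfy
$$w_2(q_{\gamma_v})=w_2(q_1)+{\rm cor}(\gamma_v,d).$$
Both $V$ and $q_1$ are defined over $\Q$. So the local invariants of the
algebras $(\gamma_v,d)$ add up to zero. Hence there is $\gamma\in F^\times$ that
agrees with every $\gamma_v$ modulo norms.

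By the Hasse--Minkowski theorem, $(E,q_\gamma)\simeq V$. The local
identifications can be chosen to send $L_{0,\ell}$ to $O_{E,\ell}$ for almost
all $\ell$. The local lattices then glue to an $\mathcal R$-stable lattice $L_g$
in the genus of $L_0$.

All maximal tori of the compact group $G(\R)$ are conjugate, and $L_{g,p}$ has a
hyperbolic basis of eigenvectors of $\mathcal R$. We may therefore choose $g$ so
that it defines a packet that is split at $p$. All lattices $L_{\tau g}$ of this
packet are $\mathcal R$-stable. By Lemma \ref{disc} and Theorem \ref{dense}, one
of them is isometric to $L_0$.
\end{proof}

An {\it ideal lattice} over $E$ is a fractional ideal of $O_E$ with a form
$q_\gamma$; see \cite{B1}. Equivalently, it is a lattice of rank $n$ on which
$O_E$ acts.

\begin{coro}\label{ideal}
Let $n\equiv0\bmod8$, and let $p$ be an odd prime. Let $E$ be a primitive CM
field of degree $n$ in which $p$ splits completely, with $E/F$ unramified at the
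finite primes. If $D_E$ is large enough in terms of $n$ and $p$, then every
positive definite, even, unimodular lattice of rank $n$ is an ideal lattice
over $E$.
\end{coro}

\begin{proof}
There are finitely many such lattices, so we may fix one of them, $L_0$. The
form $q_1$ is positive definite, which gives the action over $\R$. Let $\gamma$
generate $\fd_\ell^{-1}$. Then $(O_{E,\ell},q_\gamma)$ is even and unimodular,
and its determinant is $D_E=D_F^2$ modulo squares. Even, unimodular
$\Z_\ell$-lattices are classified by rank and determinant, so it is isometric to
$L_{0,\ell}$. Now apply Theorem \ref{hasse}.
\end{proof}

\begin{example}
Take $L_0=\Z^n$ with $q=\sum x_j^2$, and fix an odd prime $p$. Let $f\in\Z[X]$
be monic, even and irreducible of degree $n$, with $n$ distinct roots in
${\bf F}_p$. Suppose that $\Q[X]/(f)$, with the involution $X\mapsto-X$, is
primitive and has large discriminant. By Theorem \ref{hasse}, $f$ is the
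characteristic polynomial of a skew-symmetric matrix over $\Z$ as soon as it is
one over $\R$ and over every $\Z_\ell$.
\end{example}

\begin{thebibliography}{ELMV2}

\bibitem[B]{B} E. Bayer-Fluckiger, {\it Isometries of lattices and Hasse
principles}, arXiv preprint, January 2020.

\bibitem[B1]{B1} E. Bayer-Fluckiger, {\it Lattices and number fields}, Contemp.
Math. {\bf 241} (1999), 69--84.

\bibitem[BT]{BT} E. Bayer-Fluckiger, L. Taelman, {\it Automorphisms of even
unimodular lattices and equivariant Witt groups}, J. Eur. Math. Soc. {\bf 22}
(2020), 3467--3490.

\bibitem[BCM]{BCM} R. Brusamarello, P. Chuard-Koulmann, J. Morales,
{\it Orthogonal groups containing a given maximal torus}, J. Algebra {\bf 266}
(2003), 87--101.

\bibitem[CS]{CS} J. W. S. Cassels, H. P. F. Swinnerton-Dyer, {\it On the product
of three homogeneous linear forms and indefinite ternary quadratic forms},
Philos. Trans. Roy. Soc. London Ser. A {\bf 248} (1955), 73--96.

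\bibitem[DL]{DL} N.-T. Dang, J. Li, {\it Equidistribution and counting of
periodic tori in the space of Weyl chambers}, arXiv:2305.17070.

\bibitem[D]{D} W. Duke, {\it Hyperbolic distribution problems and half-integral
weight Maass forms}, Invent. Math. {\bf 92} (1988), 73--90.

\bibitem[EL]{EL} M. Einsiedler, E. Lindenstrauss, {\it On measures invariant
under tori on quotients of semisimple groups}, Ann. of Math. {\bf 181} (2015),
993--1031.

\bibitem[ELMV1]{ELMV1} M. Einsiedler, E. Lindenstrauss, Ph. Michel,
A. Venkatesh, {\it Distribution of periodic torus orbits on homogeneous spaces},
Duke Math. J. {\bf 148} (2009), 119--174.

\bibitem[ELMV2]{ELMV2} M. Einsiedler, E. Lindenstrauss, Ph. Michel,
A. Venkatesh, {\it Distribution of periodic torus orbits and Duke's theorem for
cubic fields}, Ann. of Math. {\bf 173} (2011), 815--885.

\bibitem[GM]{GM} B. Gross, C. McMullen, {\it Automorphisms of even unimodular
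lattices and unramified Salem numbers}, J. Algebra {\bf 257} (2002), 265--290.

\bibitem[HR]{HR} H. Halberstam, H.-E. Richert, {\it Sieve methods}, Academic
Press, 1974.

\bibitem[HKS]{HKS} {\it Equidistribution of toral packets on
Hilbert--Kuga--Sato varieties}, preprint, arXiv:2612.11052.

\bibitem[K]{K} I. Khayutin, {\it Arithmetic of double torus quotients and the
distribution of periodic torus orbits}, arXiv:1510.08481.

\bibitem[LW]{LW} E. Lindenstrauss, B. Weiss, {\it On sets invariant under the
action of the diagonal group}, Ergodic Theory Dynam. Systems {\bf 21} (2001),
1481--1500.

\bibitem[Li]{Li} Yu. V. Linnik, {\it Ergodic properties of algebraic fields},
Springer, 1968.

\bibitem[OM]{OM} O. T. O'Meara, {\it Introduction to quadratic forms}, Springer,
1963.

\bibitem[O]{O} T. Ono, {\it On the Tamagawa number of algebraic tori}, Ann. of
Math. {\bf 78} (1963), 47--73.

\bibitem[OAI]{OAI} OpenAI, {\it Equidistribution of prime-degree torus packets
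with arbitrary local type}; {\it Equidistribution of primitive quartic torus
packets for arbitrary orders}; {\it Equidistribution of primitive sextic torus
packets}, preprints, 2026, github.com/openai/math.

\bibitem[R]{R} M. Ratner, {\it Raghunathan's conjectures for Cartesian products
of real and $p$-adic Lie groups}, Duke Math. J. {\bf 77} (1995), 275--382.

\bibitem[Sh]{Sh} P. Shiu, {\it A Brun--Titchmarsh theorem for multiplicative
functions}, J. Reine Angew. Math. {\bf 313} (1980), 161--170.

\bibitem[St]{St} H. M. Stark, {\it Some effective cases of the Brauer--Siegel
theorem}, Invent. Math. {\bf 23} (1974), 135--152.

\bibitem[Su]{Su} D. Sullivan, {\it Disjoint spheres, approximation by imaginary
quadratic numbers, and the logarithm law for geodesics}, Acta Math. {\bf 149}
(1982), 215--237.

\bibitem[T]{T} Y. Takada, {\it Characteristic polynomials of isometries of even
unimodular lattices}, arXiv:2401.12620.

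\end{thebibliography}

\end{document}
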